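\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{rmk}[defn]{Remark}
\newtheorem{ex}[defn]{Example}

\newcommand{\field}{\mathsf{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ZB}{\mathsf{ZB}}
\newcommand{\low}{\operatorname{low}}
\newcommand{\piv}{\operatorname{piv}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\mathsf{T}}
\newcommand{\define}[1]{\textbf{#1}}

\title{Persistence Diagrams Faster Than Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that computes the persistence diagram of any filtered simplicial complex with $n$ simplices in time $O(n^{2.245})$. The previous bound is the time $O(n^\omega)$ needed to multiply matrices. For every $\omega>2$, our algorithm achieves the smaller exponent $3-1/(\omega-1)$. Without fast matrix multiplication, it takes time $\Ot(n^{2.5})$ and space $\Ot(n)$. A second, deterministic algorithm takes time $\Ot(nt^{\omega-1})$ for every filtration of a complex with a layout of width $t$. This is nearly linear for bounded treewidth and $O(n^{1.92})$ for three-dimensional images. Both algorithms treat the diagram as a M\"obius inversion and recover it from coarse to fine. Both extend to the persistence diagrams over lattices of McCleary and Patel.
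\end{abstract}

\section{Introduction}

Let $K_1\subseteq\cdots\subseteq K_\ell=K$ be a filtration of a simplicial complex with $n$ simplices. Write $f[a,b]$ for the dimension of the space of $i$-cycles of $K_a$ that bound in $K_b$. The persistence diagram \cite{CSEH} gives an interval $[a,b]$, with $a<b$, the multiplicity
\begin{equation}\label{eq:classical}
f[a,b]-f[a-1,b]-f[a,b-1]+f[a-1,b-1].
\end{equation}
The standard algorithm finds these numbers by Gaussian elimination in time $O(n^3)$ \cite{ELZ,ZC}. In 2011, Milosavljevi\'c, Morozov, and \v{S}kraba lowered this to $O(n^\omega)$, the cost of multiplying two $n\times n$ matrices \cite{MMS}. One may take $\omega=2.372$ \cite{ADVXXZ}. To our knowledge, no better general bound has been found since; see \cite{MS,KM} for recent work that uses it.

A boundary matrix is sparse, and so any single value $f[a,b]$ can be found in nearly quadratic time and nearly linear space \cite{Wiedemann}. If $K$ has small separators, it can be found faster still. Neither saving has been available for the whole diagram. The filtration dictates the order of elimination, and elimination in that order can fill the matrix.

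McCleary and Patel \cite{MP} define the diagram without reference to elimination. For them, it is the M\"obius inversion of the birth-death function $f$, a definition that makes sense over any finite lattice. They prove that it is functorial: coarsening the filtration pushes the diagram forward. They also predict that functoriality will matter for applications. In this paper, we use it to compute. We begin with a very coarse push-forward of the diagram and refine it. What is known at one level confines the next level to small subquotients of the chain space, and these can be computed without eliminating the rest of the matrix.

\paragraph{Contributions}
Our main theorem, Theorem \ref{thm:main}, gives the first three rows of the following table. The last row is Theorem \ref{thm:rips}. The notation $\Ot$ hides powers of $\log n$, and $n_i$ is the number of $i$-simplices.
\begin{center}
\renewcommand{\arraystretch}{1.3}
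\begin{tabular}{|l|l|l|}
\hline
Setting & Previous time & This paper\\ \hline
Any filtration & $O(n^\omega)$ & $\Ot(n^{3-1/(\omega-1)})$; also $O(n^{2.245})$\\ \hline
Any filtration, space $\Ot(n)$ & $\Ot(n^3)$ & $\Ot(n^{2.5})$\\ \hline
Complex of width $t$ & $O(n^\omega)$ & $\Ot(nt^{\omega-1})$\\ \hline
Dimension $i$ only & $(n_{i+1}+n_i^\omega)^{1+o(1)}$ & $\Ot(n_{i+1}+n_i^{3-1/(\omega-1)})$\\ \hline
\end{tabular}
\end{center}
These are worst-case bounds for the exact diagram. The third is deterministic, and the others allow a polynomially small probability of error. The second uses no fast matrix multiplication. Since
\[
\omega-\Big(3-\frac1{\omega-1}\Big)=\frac{(\omega-2)^2}{\omega-1},
\]
the first remains an improvement under any progress on matrix multiplication short of exponent $2$. The algorithms also apply to filtrations over lattices (Theorem \ref{thm:main}) and to Hilbert functions of two-parameter filtrations (Proposition \ref{prop:hilbert}). The first two bounds hold for zigzag filtrations (Example \ref{ex:zigzag}).

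\paragraph{Outline}
We review earlier algorithms, and the ideas we take from them, in \S\ref{sec:cost}. Notation is fixed in \S\ref{sec:prelim}. In \S\ref{sec:windows}, we show how to cut a piece out of a persistence computation. The two algorithms are built on this in \S\ref{sec:sparse} and \S\ref{sec:narrow}, in the language of matrices. We return to persistence diagrams and prove the main theorem in \S\ref{sec:diagrams}. Some common kinds of filtration are treated in \S\ref{sec:special}.

\section{The Cost of a Persistence Diagram}\label{sec:cost}

The pairing of simplices in a filtration depends only on the ranks of the lower left submatrices of its boundary matrix \cite{CEM}. In computer algebra, this pairing is called the rank profile matrix \cite{DPS}. Earlier work therefore comes from two communities.

\paragraph{Elimination}
The standard algorithm takes cubic time on some filtrations \cite{Morozov}. The algorithms of \cite{MMS,MS,DPS} arrange elimination into dense matrix products, and they store dense matrices of full size. For a matrix with many more columns than rows, the algorithm of Storjohann and Yang \cite{SY} first selects the columns that matter. This gives the earlier bound in the last row of the table.

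\paragraph{Rank Queries}
Chen and Kerber \cite{CK} locate the points of the diagram by a binary search built on the formula (\ref{eq:classical}). Each step is a sparse rank computation. The cost is about $n^2$ for each point reported, and so about $n^3$ for the whole diagram. This is the work closest to \S\ref{sec:sparse}. Our search also halves intervals, but one computation of cost about $n^2$ advances the search for as many as $n^{0.755}$ points at once.

The tools for that computation are classical: the Lanczos recurrence \cite{Lanczos}, its use over finite fields \cite{EK}, and random preconditioning \cite{precond}. We prove the versions we need. Eberly, Giesbrecht, Giorgi, Storjohann, and Villard \cite{EGGSV} obtained the exponent $3-1/(\omega-1)$ for the inverse and the null space of a sparse matrix. Those problems involve no prescribed order on the rows or columns.

\paragraph{Separators}
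Kerber, Sheehy, and \v{S}kraba \cite{KSS} answer the rank queries of Chen and Kerber by nested dissection. They beat matrix multiplication when the complex has small separators and few points of the diagram are needed. Our bound in \S\ref{sec:narrow} has no dependence on the output. Bounds of the form $n\cdot t^{O(1)}$ were known for a single rank \cite{FLSPW}. We borrow trellises from coding theory \cite{Forney}. Our recursion resembles Eppstein's offline algorithm for minimum spanning trees \cite{Eppstein}, which contracts or deletes each edge once its fate is known.

\paragraph{What Remains}
Edelsbrunner and Parsa \cite{EP} reduce the rank of a sparse matrix over $\Z/2$ to the Betti numbers of a $2$-complex of comparable size. An exponent below $2$ for all complexes would thus improve on Wiedemann's bound \cite{Wiedemann} for sparse rank. We do not close the gap between $2$ and $2.245$. We also make no claim about speed in practice.

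\section{Preliminaries}\label{sec:prelim}

We first fix the model of computation, and then describe the combinatorial data that we extract from a matrix.

\subsection{Arithmetic}

Fix a finite field $\field$; see Remark \ref{rmk:fields} for other fields. Time and space are measured in bit operations and bits on a random access machine. An algorithm succeeds \emph{with high probability} if, for any constant $c$ chosen in advance, it can be made to fail with probability at most $n^{-c}$.

Fix $2<\omega\leq3$ such that $q\times q$ matrices can be multiplied with $O(q^\omega)$ field operations. The value $\omega=3$ is allowed. We use the following known results.
\begin{enumerate}
\item[(A)] Echelon forms, kernels, and the rank profile matrix of a matrix with $O(q)$ rows and columns can be computed with $O(q^\omega)$ field operations \cite{DPS}.
\item[(B)] An $n\times n$ Vandermonde matrix, or its transpose, can be applied to a vector in time and space $\Ot(n)$ \cite{Pan}.
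\item[(C)] A nonzero polynomial of degree $d$ vanishes at a uniformly random point of $\field^N$ with probability at most $d/|\field|$ \cite{Schwartz}.
\item[(D)] Let $\omega(s)$ be the exponent of multiplying a $q\times q^s$ matrix by a $q^s\times q$ matrix. This function is convex, $\omega(1.2)<2.54$, and $\omega(1.5)<2.80$ \cite{LGU}.
\end{enumerate}
Fact (D) is used only for the number $2.245$.

\subsection{Pivots and Pairs}

Let $E$ be a finite totally ordered set. For a nonzero $y\in\field^E$, let $\low(y)$ be the largest index at which $y$ is nonzero. For $U\subseteq E$, write $y_U$ for the restriction of $y$ to $U$.

\begin{defn}
The set of \define{pivots} of a subspace $W\subseteq\field^E$ is
\[
\piv W:=\{\low(y): y\in W,\ y\neq0\}.
\]
\end{defn}

The reduced echelon basis of $W$ has one vector $w^\rho$ for each pivot $\rho$. It satisfies $\low(w^\rho)=\rho$, and it is $1$ at $\rho$ and $0$ at every other pivot. In particular, restriction is an isomorphism $W\to\field^{\piv W}$.

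\begin{defn}
Let $D$ be a matrix with a totally ordered set of rows $R$ and with columns $1,\dots,N$. Let $B_j\subseteq\field^R$ be the span of its first $j$ columns, and let $\Pi_j:=\piv B_j$. The set $\Pi_j$ contains $\Pi_{j-1}$ and at most one more row. If $\Pi_j\setminus\Pi_{j-1}=\{\rho\}$, we call $(\rho,j)$ a \define{pair} of $D$.
\end{defn}

\begin{prop}\label{prop:count}
For every initial segment $R'\subseteq R$ and every $j$, the dimension of $B_j\cap\field^{R'}$ is the number of pairs $(\rho,j')$ with $\rho\in R'$ and $j'\leq j$.
\end{prop}
\begin{proof}
A combination of the reduced echelon basis of $B_j$ lies in $\field^{R'}$ exactly when it involves only vectors $w^\rho$ with $\rho\in R'$. The dimension is therefore $|\Pi_j\cap R'|$.
\end{proof}

Thus the set of pairs is the M\"obius inversion of $(R',j)\mapsto\dim(B_j\cap\field^{R'})$. It is determined by ranks of submatrices, so it is unchanged by an extension of the field. After reversing the rows, it is the rank profile matrix in (A).

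\section{Minors and Windows}\label{sec:windows}

We now show that partial knowledge of the pivots allows us to discard coordinates.

\begin{defn}
Let $W\subseteq\field^E$ be a subspace, and let $I,U\subseteq E$ be disjoint. The \define{minor} $W[I;U]$ is the subspace
\[
W[I;U]:=\{y_U: y\in W,\ y_I=0\}\subseteq\field^U.
\]
We say that the coordinates in $I$ are \emph{zeroed} and those outside $I\cup U$ are \emph{forgotten}.
\end{defn}

\begin{lem}\label{lem:minor}
Suppose that $I\subseteq\piv W$, and that every pivot of $W$ outside $I\cup U$ is smaller than every element of $U$. Then $\piv W[I;U]=U\cap\piv W$.
\end{lem}
\begin{proof}
The vectors of $W$ that vanish on $I$ are spanned by the $w^\rho$ with $\rho\in\piv W\setminus I$. If $\rho\notin U$, then $w^\rho$ vanishes on $U$. If $\rho\in U$, then $\low(w^\rho_U)=\rho$. So the restrictions $w^\rho_U$, for $\rho\in U\cap\piv W$, form an echelon basis of the minor.
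\end{proof}

The lemma places no condition on how $I$ and $U$ are interleaved in $E$. This is what frees us from the order of elimination.

\begin{defn}
Let $0\leq a\leq b\leq N$. The \define{window} $D_{a,b}$ is the matrix with rows $\Pi_b\setminus\Pi_a$ and columns $a+1,\dots,b$ defined as follows. Add to column $j$ of $D$ the unique vector of $B_a$ that makes it vanish on $\Pi_a$. The restriction of the result to $\Pi_b\setminus\Pi_a$ is column $j$ of $D_{a,b}$.
\end{defn}

A window has at most as many rows as columns. The \emph{graph} of a matrix $D$ is the subspace $\{(x,y):y=Dx\}$. It has a coordinate $x_j$ for each column and a coordinate $y_\rho$ for each row.

\begin{prop}\label{prop:window}
The pairs of $D_{a,b}$ are the pairs $(\rho,j)$ of $D$ with $a<j\leq b$. The graph of $D_{a,b}$ is the minor of the graph of $D$ that zeroes $x_j$ for $j>b$ and $y_\rho$ for $\rho\in\Pi_a$, and forgets $x_j$ for $j\leq a$ and $y_\rho$ for $\rho\notin\Pi_b$.
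\end{prop}
\begin{proof}
Let $a\leq j\leq b$. Before restriction, the corrected columns $a+1,\dots,j$ span $B_j$ together with $B_a$. They vanish on $\Pi_a$, whereas no nonzero vector of $B_a$ does. Hence they span $\{y\in B_j:y_{\Pi_a}=0\}$, and the corresponding columns of $D_{a,b}$ span $B_j[\Pi_a;\Pi_b\setminus\Pi_a]$. Since $\Pi_a\subseteq\Pi_j\subseteq\Pi_b$, Lemma \ref{lem:minor} shows that the pivots of this space are $\Pi_j\setminus\Pi_a$. This proves the first claim.

For the second, fix $x_{a+1},\dots,x_b$ and set the later $x_j$ to zero. As $x_1,\dots,x_a$ vary, $y=Dx$ runs over a coset of $B_a$. The condition $y_{\Pi_a}=0$ selects the vector of this coset used to define $D_{a,b}$.
\end{proof}

\begin{ex}
Take the boundary of a triangle over $\Z/2$, with vertices $u<v<w$ as rows and edges $vw,uw,uv$ as columns $1,2,3$. Then $\Pi_1=\{w\}$ and $\Pi_3=\{v,w\}$. The corrected columns $2$ and $3$ both equal $u+v$. So $D_{1,3}$ is the matrix $(1\ \ 1)$ with the single row $v$, and its one pair is $(v,2)$.
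\end{ex}

\begin{rmk}
Knowing $\Pi_j$ for a few values of $j$ amounts to knowing the push-forward of the pairs along the map that rounds each column up to the next of these values. Compare this with the functoriality of M\"obius inversion in \cite[\S6.1]{MP}. Proposition \ref{prop:window} realizes each fiber of the push-forward as the set of pairs of a smaller matrix. Both of our algorithms repeatedly halve these fibers.
\end{rmk}

\section{Sparse Matrices}\label{sec:sparse}

We now compute the pairs of a matrix that is \emph{sparse of size $n$}, meaning that it has $O(n)$ rows and columns and $\Ot(n)$ nonzero entries. Throughout this section, we replace $\field$ by an extension with at least $n^c$ elements for a large constant $c$. Its degree is $O(\log n)$, so this costs only logarithmic factors.

\subsection{Streaming an Inverse}

We need to produce the inverse of a matrix as a sum of rank one matrices, one term at a time. The first lemma ensures that the recurrence we use does not divide by zero.

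\begin{lem}\label{lem:generic}
Let $A$ be a $k\times k$ matrix whose leading principal minors are all nonzero. Let $\lambda,u,v$ be vectors of $k$ indeterminates each, $\Lambda:=\diag(\lambda)$, and $C:=\Lambda A$. For $1\leq l\leq k$, the determinant
\[
\Delta_l:=\det\big(u^\tr C^{a+b+1}v\big)_{0\leq a,b<l}
\]
is a nonzero polynomial of degree $l(l+2)$.
\end{lem}
\begin{proof}
We first show, by induction on $k$, that
\[
g_A(\lambda,v):=\det[\,v,\ Cv,\ \dots,\ C^{k-1}v\,]
\]
is nonzero. For $k=1$ it is $v_1$. For $k>1$, set $\lambda_k=0$, so that the last row of $C$ vanishes. Let a prime denote deletion of the last row and, for a matrix, of the last column. Put $w:=(Cv)'$. For $j\geq1$, the vector $C^jv$ is $(C')^{j-1}w$ followed by a zero. Expanding along the last row gives
\[
g_A|_{\lambda_k=0}=\pm v_k\det[\,w,\ C'w,\ \dots,\ (C')^{k-2}w\,].
\]
At $v_k=0$ we have $w=C'v'$, and the last determinant becomes $\det(C')\,g_{A'}(\lambda',v')$. This is nonzero by induction. Both factors on the right are thus nonzero polynomials, and so is $g_A$.

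Next, the matrix defining $\Delta_k$ is a product of three square matrices, so
\[
\Delta_k=\det[\,u,\ C^\tr u,\ \dots,\ (C^\tr)^{k-1}u\,]\cdot\det C\cdot g_A(\lambda,v).
\]
Since $\Lambda C^\tr=(\Lambda A^\tr)\Lambda$, the first factor equals $g_{A^\tr}(\lambda,\Lambda u)/\det\Lambda$. It is nonzero because $u\mapsto\Lambda u$ is an invertible change of variables over $\field(\lambda)$. Hence $\Delta_k\neq0$.

For $l<k$, set $\lambda_i=u_i=v_i=0$ for all $i>l$. This turns $\Delta_l$ into the corresponding determinant for the leading $l\times l$ submatrix of $A$, which we have just shown to be nonzero. Finally, entry $(a,b)$ is homogeneous of degree $a+b+3$, which gives the degree.
\end{proof}

\begin{lem}\label{lem:lanczos}
In Lemma \ref{lem:generic}, give $\lambda,u,v$ values for which every $\Delta_l$ is nonzero. Then
\begin{equation}\label{eq:inverse}
A^{-1}=\sum_{l=0}^{k-1}\frac{p_l\,(\Lambda r_l)^\tr}{\delta_l}
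\end{equation}
for vectors $p_l,r_l$ and scalars $\delta_l$ that can be generated in order. Each step takes $O(1)$ applications of $A$ and $A^\tr$ to a vector and $O(k)$ further operations. Only $O(1)$ vectors are stored.
\end{lem}
\begin{proof}
Consider the symmetric bilinear form $\langle\phi,\psi\rangle:=u^\tr C\phi(C)\psi(C)v$ on $\field[x]$. The Gram determinant of $1,x,\dots,x^{l-1}$ is $\Delta_l$. So the Gram--Schmidt process gives orthogonal monic polynomials $\phi_0,\dots,\phi_{k-1}$, of degrees $0,\dots,k-1$, with $\delta_l:=\langle\phi_l,\phi_l\rangle\neq0$. Because $\langle x\phi,\psi\rangle=\langle\phi,x\psi\rangle$, the polynomial $x\phi_l$ is orthogonal to $\phi_j$ for $j<l-1$, and $\langle x\phi_l,\phi_{l-1}\rangle=\delta_l$. Therefore
\begin{equation}\label{eq:recurrence}
\phi_{l+1}=\Big(x-\frac{\langle x\phi_l,\phi_l\rangle}{\delta_l}\Big)\phi_l-\frac{\delta_l}{\delta_{l-1}}\phi_{l-1},
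\end{equation}
where the last term is absent for $l=0$.

Put $p_l:=\phi_l(C)v$ and $r_l:=\phi_l(C^\tr)u$. We have $\delta_l=r_l^\tr Cp_l$ and $\langle x\phi_l,\phi_l\rangle=r_l^\tr C^2p_l$. So Equation (\ref{eq:recurrence}) generates these vectors at the stated cost. Orthogonality says that
\[
[\,r_0,\dots,r_{k-1}\,]^\tr\; C\;[\,p_0,\dots,p_{k-1}\,]=\diag(\delta_0,\dots,\delta_{k-1}).
\]
All three matrices on the left are therefore invertible, and $C^{-1}=\sum_l p_lr_l^\tr/\delta_l$. Now use $A^{-1}=C^{-1}\Lambda$.
\end{proof}

\subsection{Computing a Minor}

The next proposition computes a whole minor. For $q\leq n^{1/(\omega-1)}$, it matches Wiedemann's bound for a single rank, up to logarithmic factors.

\begin{prop}\label{prop:schur}
Let $M$ be sparse of size $n$, and let $1\leq q\leq n$. Let $I$ be a set of linearly independent rows of $M$, and let $U$ be a set of at most $2q$ other rows. With high probability, a basis of $(\im M)[I;U]$ can be computed in time $\Ot(n^2+nq^{\omega-1})$ and space $\Ot(n+q^2)$. If $q=O(n^{1/1.324})$, it can also be computed in time $\Ot(n^2)$, using more space.
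\end{prop}
\begin{proof}
Delete the rows outside $I\cup U$, and list the $k:=|I|$ rows of $I$ first. Append zero columns, if needed, so that the number $N$ of columns is at least $k+|U|$. Choose distinct $\xi_1,\dots,\xi_N\in\field$ and random $z_1,\dots,z_N\in\field$. Let $G$ be the $N\times(k+|U|)$ matrix with entries $G_{jl}:=z_j\xi_j^{\,l-1}$, and write
\[
MG=\begin{pmatrix}A&X\\ Y&H\end{pmatrix},
\]
where $A$ is $k\times k$. We never form this product. By (B), each block and its transpose can be applied to a vector in time $\Ot(n)$.

Let $S$ be any set of $s$ independent rows of $M$. By the Cauchy--Binet formula, the determinant of $MG$ on the rows $S$ and the first $s$ columns is
\[
\sum_{|J|=s}\det M_{S,J}\ \prod_{j\in J}z_j\prod_{\substack{j,j'\in J\\ j<j'}}(\xi_{j'}-\xi_j).
\]
This is a nonzero polynomial in $z$ of degree $s$. Apply (C) to the initial segments of $I$ and to one maximal independent set of rows. With high probability, all leading principal minors of $A$ are nonzero, and $MG$ has the same rank as $M$. The latter gives $\im MG=\im M$. A vector $MG(x_1,x_2)$ vanishes on $I$ exactly when $x_1=-A^{-1}Xx_2$. Hence
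\[
(\im M)[I;U]=\im\big(H-YA^{-1}X\big).
\]

Compute $H$ one column at a time, in time $\Ot(nq)$. Choose $\lambda,u,v$ at random. By Lemma \ref{lem:generic} and (C), Lemma \ref{lem:lanczos} applies with high probability, and
\begin{equation}\label{eq:stream}
YA^{-1}X=\sum_{l=0}^{k-1}\frac{(Yp_l)\,(X^\tr\Lambda r_l)^\tr}{\delta_l}.
\end{equation}
The two vectors in each term have length at most $2q$. Generating all of them, in order, takes time $\Ot(n^2)$. Collect $q$ terms at a time, add them to a running total with one matrix product of size $O(q)$, and discard them. There are $O(n/q)$ such products. One use of (A) then gives a basis. This proves the first bound.

For the second bound, keep all the vectors and evaluate Equation (\ref{eq:stream}) as one rectangular product. By (D), we have $\omega(1.324)<2.648=2\cdot1.324$, so this product takes time $O(n^2)$. The use of (A) also takes time $O(n^2)$, since we may take $\omega=2.372$.
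\end{proof}

\subsection{Refinement}

Fix a matrix $D$ that is sparse of size $n$, and an integer $1\leq q\leq n$. A \emph{call} is one use of Proposition \ref{prop:schur}, with fresh random choices, followed by $O(1)$ uses of (A) in size $O(q)$.

\begin{lem}\label{lem:refine}
Given $j$ and sets of rows $I\subseteq\Pi_j\subseteq J$, we can find $\Pi_j$ with $\lceil|J\setminus I|/q\rceil$ calls.
\end{lem}
\begin{proof}
Let $U$ consist of the $q$ largest elements of $J\setminus I$, or of all of them if there are fewer. Let $M$ consist of the first $j$ columns of $D$. Since $I\subseteq\Pi_j$, the restriction $B_j\to\field^I$ is onto, so the rows $I$ of $M$ are independent. One call therefore finds the pivots of $B_j[I;U]$. Any pivot of $B_j$ outside $I\cup U$ lies in $J\setminus(I\cup U)$, and so is smaller than every element of $U$. By Lemma \ref{lem:minor}, the call has found $U\cap\Pi_j$. Add these rows to $I$, remove the rest of $U$ from $J$, and repeat.
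\end{proof}

\begin{prop}\label{prop:sparse}
With high probability, the pairs of $D$ can be computed in time
\[
\Ot\big(n^3/q+n^2q^{\omega-2}\big)
\]
and space $\Ot(n+q^2)$. They can also be computed in time $O(n^{2.245})$.
\end{prop}
\begin{proof}
We know that $\Pi_0=\emptyset$. Lemma \ref{lem:refine}, with $I=\emptyset$ and $J=R$, finds $\Pi_N$ in $O(n/q)$ calls. We now process intervals $(a,b]$ of columns for which $\Pi_a$ and $\Pi_b$ are known, starting with $(0,N]$.

Suppose $b-a>q$, and let $j:=\lfloor(a+b)/2\rfloor$. We have $\Pi_a\subseteq\Pi_j\subseteq\Pi_b$ and $|\Pi_b\setminus\Pi_a|\leq b-a$. So Lemma \ref{lem:refine} finds $\Pi_j$ with at most $2(b-a)/q$ calls. Continue with $(a,j]$ and $(j,b]$. The intervals at one depth are disjoint, and hence each of the $O(\log n)$ depths uses $O(n/q)$ calls.

Suppose $b-a\leq q$. There are $O(n/q)$ such final intervals. Let $M$ consist of the first $b$ columns of $D$, with $b-a$ extra rows that read off the coordinates $x_{a+1},\dots,x_b$. Make one call with $I:=\Pi_a$, and with $U$ the union of $\Pi_b\setminus\Pi_a$ and the extra rows. By Proposition \ref{prop:window}, the resulting minor is the graph of $D_{a,b}$. Use (A) to recover this matrix and its pairs. By the same proposition, these are the pairs of $D$ with column in $(a,b]$.

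We need not store the sets $\Pi_j$ separately. It is enough to record, for each row of $\Pi_N$, the current interval that contains its partner. In all, there are $\Ot(n/q)$ calls, and with high probability none fails. Proposition \ref{prop:schur} now gives the first bound. Its second bound, with $q=\lceil n^{1/1.324}\rceil$, gives time $\Ot(n^{3-1/1.324})=O(n^{2.245})$.
\end{proof}

\section{Narrow Matrices}\label{sec:narrow}

We now turn to matrices with small separators. Their windows need not be sparse, but they have short descriptions of another kind.

\begin{defn}
A \define{layout of width $t$} of a finite graph is a listing of its vertices such that every initial segment contains at most $t$ vertices with a neighbor outside the segment. A layout of a matrix is a layout of the bipartite graph that joins a row to a column when their entry is nonzero. A layout of a simplicial complex is a layout of the graph that joins each simplex to its facets.
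\end{defn}

The least possible width is the pathwidth. A layout is unrelated to the orders on the rows and columns that define the pairs. In this section $1\leq t\leq n$, and a \emph{step} is a constant number of uses of (A) in size $O(t)$.

\subsection{Trellises}

\begin{defn}
A \define{trellis} of length $\ell$ for a subspace $W\subseteq\field^E$ consists of the following data: a partition $E=E_1\sqcup\cdots\sqcup E_\ell$ into possibly empty sets of size at most $2t$; coordinate spaces $S_0,\dots,S_\ell$ of dimension at most $t$, with $S_0=S_\ell=0$; and subspaces
\[
W_h\subseteq S_{h-1}\oplus\field^{E_h}\oplus S_h,
\]
called \emph{sections} and given by bases. We require that $y\in W$ if and only if there are \emph{states} $s_h\in S_h$ with $(s_{h-1},y_{E_h},s_h)\in W_h$ for all $h$.
\end{defn}

\begin{lem}\label{lem:build}
Let $D$ have $O(n)$ rows and columns and a given layout of width $t$. Then a trellis of length $O(n/t)$ for the graph of $D$ can be built in $O(n/t)$ steps.
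\end{lem}
\begin{proof}
Cut the layout into consecutive blocks $E_h$ of size $t$, the last possibly smaller. Let $L_h:=E_1\cup\cdots\cup E_h$. Let $V_h$ be the set of vertices of $L_h$ with a neighbor outside $L_h$, and put $S_h:=\field^{V_h}$. The \emph{remainder} of a row $\rho\in L_h$ at stage $h$ is
\[
y_\rho-\sum_{j\in L_h}D_{\rho j}x_j.
\]
The state $s_h$ is to hold $x_j$ for each column $j\in V_h$ and the remainder of each row $\rho\in V_h$.

Note that $V_h\subseteq V_{h-1}\cup E_h$, and that every neighbor of $E_h$ in $L_{h-1}$ lies in $V_{h-1}$. So the new remainders of all rows in $V_{h-1}\cup E_h$ are linear functions of $s_{h-1}$ and the coordinates in $E_h$. Define $W_h$ by two linear conditions: $s_h$ holds the intended values, and each row of $(V_{h-1}\cup E_h)\setminus V_h$ has remainder zero. Every row meets the second condition exactly once, at a stage when all its neighbors are in $L_h$. Together, the conditions say that $y=Dx$.
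\end{proof}

Two consecutive sections can be \emph{merged} in one step: impose both conditions and forget the state between them. This does not change the subspace described.

\begin{lem}\label{lem:shorten}
Given a trellis of length $\ell$ for $W$, we can build a trellis of length at most $|U|/t+1$ for any minor $W[I;U]$ in $O(\ell)$ steps.
\end{lem}
\begin{proof}
Zero and forget the appropriate coordinates in each section, keeping the states. This gives a trellis for the minor. Then sweep from left to right, merging the current section with the next whenever they have at most $2t$ coordinates of $U$ between them. Afterwards, any two consecutive sections have more than $2t$ such coordinates, which bounds the length.
\end{proof}

The pivots of a space depend on an order that may jump arbitrarily among the sections. The next lemma shows that one sweep finds them anyway.

\begin{lem}\label{lem:sweep}
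Given a trellis of length $\ell$ for $W\subseteq\field^E$ and any total order on $E$, we can find $\piv W$ in $O(\ell)$ steps.
\end{lem}
\begin{proof}
For this proof, allow $|E_1|\leq3t$. Define two subspaces of $\field^{E_1}$:
\[
W^-:=\{y:(y,0)\in W_1\},\qquad W^+:=\{y:(y,s)\in W_1\text{ for some }s\in S_1\}.
\]
A vector of $W^-$, extended by zeros, lies in $W$. A vector of $W$ restricts to a vector of $W^+$, and this restriction preserves $\low$ whenever $\low$ lies in $E_1$. Therefore
\[
\piv W^-\ \subseteq\ E_1\cap\piv W\ \subseteq\ \piv W^+.
\]
The outer two sets differ by at most $t$ elements, because
\[
\dim W^+\leq\dim W_1\leq\dim W^-+\dim S_1.
\]

Report the elements of $\piv W^-$ and zero these coordinates. Forget the coordinates in $E_1\setminus\piv W^+$, none of which is a pivot. By Lemma \ref{lem:minor}, the pivots of the resulting minor are exactly the unreported pivots of $W$. Only the first section has changed, and at most $t$ of its coordinates remain. Merge it with the next section and repeat. Each round is one step. In the last round $S_1=0$, so $W^-=W^+$ and no coordinate remains.
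\end{proof}

\subsection{Refinement}

\begin{prop}\label{prop:narrow}
Let $D$ have $O(n)$ rows and columns and a given layout of width $t$. Then the pairs of $D$ can be computed deterministically in time $\Ot(nt^{\omega-1})$.
\end{prop}
\begin{proof}
We represent each matrix by a trellis for its graph, starting from Lemma \ref{lem:build}. Each space $B_j$ is a minor of the graph. So Lemmas \ref{lem:shorten} and \ref{lem:sweep} find any one set $\Pi_j$ in $O(\ell)$ steps, where $\ell$ is the length of the trellis. Once $\Pi_a$ and $\Pi_b$ are known, Proposition \ref{prop:window} and Lemma \ref{lem:shorten} give a trellis for the graph of $D_{a,b}$ in $O(\ell)$ more steps. That graph has at most $2(b-a)$ coordinates, so its trellis has length at most $2(b-a)/t+1$.

First replace $D$ by $D_{0,N}$, which has the same pairs. Now consider a matrix with $c$ columns, at most $c$ rows, and a trellis of length at most $2c/t+1$. If $c\leq t$, merge all sections, recover the matrix, and find its pairs, in $O(1)$ steps. If $c>t$, form the windows on the two halves of its columns in $O(c/t)$ steps, and recurse on both. By Proposition \ref{prop:window}, the two results together are the pairs of the matrix.

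Each of the $O(\log n)$ depths takes $O(n/t)$ steps, and a step takes time $\Ot(t^\omega)$.
\end{proof}

\section{Persistence Diagrams}\label{sec:diagrams}

We now translate the last two sections into the setting of \cite{MP}. Let $P$ be a finite lattice with top element $\top$. Write $\bar P$ for its set of intervals $[a,b]$, where $[a,b]\preceq[c,d]$ means $a\leq c$ and $b\leq d$. A \emph{$P$-filtration} of $K$ is a monotone map $F$ from $P$ to the subcomplexes of $K$ with $F(\top)=K$. Write $\mathsf C_i$, $\mathsf Z_i$, and $\mathsf B_i$ for chains, cycles, and boundaries over $\field$.

\begin{defn}[\cite{MP}]
The \define{$i$-th birth-death function} of $F$ is
\[
\ZB_iF[a,b]:=\begin{cases}\dim\big(\mathsf Z_iF(a)\cap\mathsf B_iF(b)\big)&\text{if }b\neq\top,\\ \dim\mathsf Z_iF(a)&\text{if }b=\top.\end{cases}
\]
The \define{$i$-th persistence diagram} of $F$ is its M\"obius inversion, that is, the unique $\sigma:\bar P\to\Z$ with $\ZB_iF(J)=\sum_{I\preceq J}\sigma(I)$ for all $J\in\bar P$.
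\end{defn}

For a chain whose top is an added index $\infty$, this agrees off the diagonal with the classical diagram \cite[\S9.1]{MP}. We work over $P=Q\times T$, where $Q$ is any finite lattice and $T$ is a chain of integers with $O(\log n)$ bits. The classical case is $|Q|=1$, and an arbitrary lattice is the case $|T|=1$. The filtration is given by its \emph{entry times}: for $u\in Q$ and a simplex $\alpha$, let $e_u(\alpha)$ be the least $s\in T$ with $\alpha\in F(u,s)$, or $\infty$ if there is none. A diagram is output as the list of its nonzero values.

\begin{lem}\label{lem:slice}
Fix $i$ and $[u,v]\in\bar Q$. Let $\tau_{[u,v]}:\bar T\to\Z$ be the M\"obius inversion of
\[
[s,s']\longmapsto\ZB_iF\big[(u,s),(v,s')\big].
\]
Then $\tau_{[u,v]}$ has at most $n$ nonzero values. They can be read from the pairs of at most two boundary matrices of $K$, with suitably ordered rows and columns.
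\end{lem}
\begin{proof}
Sort the rows of $\partial_{i+1}$ by $e_u$ and its columns by $e_v$. Every boundary is a cycle, so
\[
\mathsf Z_iF(u,s)\cap\mathsf B_iF(v,s')=\mathsf C_iF(u,s)\cap\mathsf B_iF(v,s').
\]
By Proposition \ref{prop:count}, the dimension of this space is the number of pairs $(\alpha,\beta)$ with $e_u(\alpha)\leq s$ and $e_v(\beta)\leq s'$. As $s\leq s'$, these two conditions say that the interval
\[
\big[e_u(\alpha),\ \max\{e_u(\alpha),e_v(\beta)\}\big]
\]
precedes $[s,s']$. If $v$ is not the top of $Q$, then $\tau_{[u,v]}$ therefore counts these intervals, over all pairs with finite entry times.

Suppose $v$ is the top of $Q$. We must correct the values at $s'=\max T$ to $\dim\mathsf Z_iF(u,s)$. This is the number of $\alpha\in\piv\mathsf Z_iK$ with $e_u(\alpha)\leq s$, and so far we have counted those in the subset $\piv\mathsf B_iK$. So add the interval $[e_u(\alpha),\max T]$ for each $\alpha\in\piv\mathsf Z_iK\setminus\piv\mathsf B_iK$ with $e_u(\alpha)$ finite. The set $\piv\mathsf Z_iK$ consists of the unpaired columns of $\partial_i$, where the $i$-simplices are ordered as before. Each $i$-simplex contributes at most one interval.
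\end{proof}

\begin{thm}[Complexity]\label{thm:main}
Let $K$ be a simplicial complex with $n$ simplices, filtered over a chain. Its persistence diagrams in all dimensions can be computed
\begin{enumerate}
\item with high probability, in time $\Ot(n^{3-1/(\omega-1)})$, and also in time $O(n^{2.245})$;
\item with high probability, in time $\Ot(n^{2.5})$ and space $\Ot(n)$, without fast matrix multiplication;
\item deterministically, in time $\Ot(nt^{\omega-1})$, given a layout of $K$ of width $t\geq1$.
\end{enumerate}
Suppose instead that $K$ is filtered over $Q\times T$, where $Q$ is a finite lattice with $h$ intervals. Then the time bounds hold after multiplying by $h$ and by powers of $\log h$, with $\Ot(h^2n+h^3)$ further operations on integers. If $Q$ is a chain, this extra term can be dropped.
\end{thm}
\begin{proof}
An $i$-simplex has $2^{i+1}-1$ faces, so $\dim K\leq\log_2n$. There are thus $O(\log n)$ boundary matrices, and each is sparse of size $n$. A layout of $K$ restricts to a layout of each of them, however the rows and columns are sorted.

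For a chain, Lemma \ref{lem:slice} reduces the problem to computing pairs. The first two statements follow from Proposition \ref{prop:sparse}. For the first, take $q=\lceil n^{1/(\omega-1)}\rceil$. For the second, take $\omega=3$ and $q=\lceil\sqrt n\,\rceil$. The third statement follows from Proposition \ref{prop:narrow}.

For $P=Q\times T$, we have $\bar P=\bar Q\times\bar T$, and M\"obius inversion over a product can be done one factor at a time \cite{Rota}. Thus
\[
\sigma(J,\cdot)=\sum_{I\preceq J}\mu(I,J)\,\tau_I\qquad\text{for all }J\in\bar Q,
\]
where $\mu$ is the M\"obius function of $\bar Q$. Compute the $h$ functions $\tau_I$ by Lemma \ref{lem:slice}, taking the extension field in \S\ref{sec:sparse} to have at least $(nh)^c$ elements. The function $\mu$ takes $O(h^3)$ operations, and the sums have $O(h^2n)$ terms in all. If $Q$ is a chain, each sum involves at most four intervals $I$, as in (\ref{eq:classical}).
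\end{proof}

\begin{rmk}\label{rmk:fields}
A boundary matrix has entries $0$ and $\pm1$, so its pairs depend only on the characteristic of the field. In characteristic zero, they are determined by the ranks of at most $n^2$ submatrices. Choose a largest nonzero minor in each. These integers are at most $n^n$ in absolute value, so at most $n^3\log_2n$ primes divide one of them. A random prime with $c\log n$ bits, for $c$ large, avoids them all with high probability. Working modulo this prime costs only logarithmic factors. So all our time bounds hold, with high probability, for every coefficient field.
\end{rmk}

\begin{ex}\label{ex:images}
Triangulate a $k\times k\times k$ array of voxels in the standard way, so that $n=\Theta(k^3)$. List the simplices by the first coordinate of their barycenters. This layout has width $O(k^2)$. The diagrams of any image on this array can therefore be computed in time $\Ot(n^{(2\omega+1)/3})=O(n^{1.92})$.
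\end{ex}

\begin{ex}
Suppose the graph joining each simplex to its facets comes with a tree decomposition of bounded width. Deleting a suitable bag leaves components with at most half of the vertices each. List that bag first, and then list the components one after another, recursively. A listed vertex with an unlisted neighbor lies in one of the $O(\log n)$ bags on the current branch of the recursion. So $t=O(\log n)$, and the diagrams of every filtration of $K$ over a chain can be computed in time $\Ot(n)$.
\end{ex}

\section{Special Filtrations}\label{sec:special}

We finish with two settings that need a little more work. In the first, the boundary matrix has far more columns than rows. In the second, the filtration is not indexed by a chain.

\subsection{Rips Filtrations}

A Rips complex on $v$ points has about $v^{i+1}$ simplices of dimension $i$. We show that the simplices of the highest relevant dimension contribute only a nearly linear term. Put $\kappa:=3-1/(\omega-1)$. We use one more known result.
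\begin{enumerate}
\item[(E)] An invertible $m\times m$ matrix with $\Ot(m)$ nonzero entries can be inverted with an expected $\Ot(m^\kappa)$ field operations \cite{EGGSV}.
\end{enumerate}
The sampling argument below is that of Karger, Klein, and Tarjan \cite{KKT}.

\begin{thm}\label{thm:rips}
Let $K$ be filtered over a chain. With high probability, its $i$-th persistence diagram can be computed in time $\Ot(n_{i+1}+n_i^\kappa)$. In particular, the first diagram of the Rips filtration of any metric space with $v$ points can be computed in time $O(v^{4.55})$.
\end{thm}
\begin{proof}
Let $m:=n_i$, and extend the field as in \S\ref{sec:sparse}. After deleting its zero rows, $\partial_i$ is sparse of size $\Ot(m)$, so Proposition \ref{prop:sparse} applies. By Lemma \ref{lem:slice}, it remains to find the pairs of $\partial_{i+1}$, which has $m$ rows.

We find the pairs of the submatrix on a nonempty set $X$ of columns recursively. Form $H\subseteq X$ by tossing a fair coin for each column, and find the pairs of the submatrix on $H$. Call a column of $X$ \emph{light} if it is not spanned by the columns of $H$ that precede it. Every paired column of $X$ is light, and deleting unpaired columns changes no pair. So it suffices to run Proposition \ref{prop:sparse} on the light columns.

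There are few light columns. Toss the coins in the order of the columns. Whether a column is light is settled before its own toss. Each light column that joins $H$ raises the rank of $H$, which cannot exceed $m$. The number of light columns is therefore stochastically dominated by the number of tosses needed to see $m$ heads. With high probability, it is $O(m+\log n)$.

To identify the light columns, let $M$ be the matrix formed by the paired columns of $H$, in order, followed by the unit vectors of the unpaired rows. It is an invertible $m\times m$ matrix with $\Ot(m)$ nonzero entries. Compute $M^{-1}$ by (E). A column $x$ that comes after exactly $k$ paired columns of $H$ is light if and only if $M^{-1}x$ has a nonzero entry beyond position $k$. Choose random $\zeta_1,\dots,\zeta_m\in\field$, and form the row vectors
\[
y_k:=\sum_{l>k}\zeta_l\cdot(\text{row $l$ of }M^{-1}),\qquad 0\leq k\leq m,
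\]
with $O(m^2)$ operations. If $x$ is not light, then $y_kx=0$. If it is light, then $y_kx\neq0$ with high probability, by (C). Each test takes time $\Ot(1)$ because $x$ has $i+2$ nonzero entries.

Each level of the recursion thus takes time $\Ot(n_{i+1}+m^\kappa)$. With high probability, there are $O(\log n)$ levels. For the last claim, use $n_1\leq v^2$, $n_2\leq v^3$, and $\kappa<2.272$.
\end{proof}

\subsection{Two Parameters and Zigzags}

Suppose a two-parameter filtration has $k$ values of one parameter, such as density, and any number of values of the other, such as scale. Theorem \ref{thm:main} computes its whole diagram in time $\Ot(k^2n^{2.245})$. This is useful for moderate $k$. When $k$ is comparable to $n$, it does not improve on the $O(n^4)$ algorithm of Morozov and Patel \cite{MoP}.

For a simpler invariant, we can remove the dependence on $k$. A filtration over a product of two chains is \emph{one-critical} if each simplex $\alpha$ enters at a single minimal index $(e_1(\alpha),e_2(\alpha))$. Its \emph{Hilbert function} is $a\mapsto\dim H_iF(a)$. The algorithm of Lesnick and Wright \cite{LW} finds this function in cubic time.

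\begin{prop}\label{prop:hilbert}
The M\"obius inversion of the Hilbert function of a one-critical two-parameter filtration has $O(n)$ nonzero values. It can be computed within each of the three bounds of Theorem \ref{thm:main} for chains.
\end{prop}
\begin{proof}
For each $j$, let $D$ be the matrix of $z\mapsto(z,\partial_jz)$. Sort its columns by $e_1$. Put the rows that copy $z$ first, sorted by $e_2$, and the rows of $\partial_j$ last. Fix an index $a=(a_1,a_2)$. Consider the vectors that lie in the span of the columns with $e_1\leq a_1$ and are supported on the copying rows with $e_2\leq a_2$. They are exactly the vectors $(z,0)$ with $z\in\mathsf Z_jF(a)$. By Proposition \ref{prop:count}, the M\"obius inversion of $\dim\mathsf Z_jF$ has one point $(e_1(\beta),e_2(\alpha))$ for each pair $(\alpha,\beta)$ in which $\alpha$ is a copying row.

The matrix $D$ is sparse of size $n$. A layout of $K$ of width $t$ gives a layout of $D$ of width $t+1$, by listing each copying row just after its column. So Propositions \ref{prop:sparse} and \ref{prop:narrow} apply. Finally,
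\[
\dim H_iF=\dim\mathsf Z_iF-\dim\mathsf C_{i+1}F+\dim\mathsf Z_{i+1}F,
\]
and the M\"obius inversion of $\dim\mathsf C_{i+1}F$ is the list of entry indices of the $(i+1)$-simplices.
\end{proof}

\begin{ex}\label{ex:zigzag}
Consider a zigzag filtration that starts from the empty complex and makes $n$ insertions and deletions of simplices. Dey and Hou \cite{DH} convert it, in time $\Ot(n)$, into an ordinary filtration of a $\Delta$-complex with $O(n)$ cells whose pairs give the zigzag barcode over $\Z/2$. The boundary matrices of this complex are sparse of size $n$. By Proposition \ref{prop:sparse}, the zigzag barcode can be computed with high probability in time $O(n^{2.245})$, or in time $\Ot(n^{2.5})$ and space $\Ot(n)$.
\end{ex}

\end{document}
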